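\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Hess}{\mathrm{Hess}}

\begin{document}
\title[A Non-flat Shrinking Soliton]{A Non-flat Shrinking Ricci Soliton on Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete shrinking gradient Ricci soliton on $\R^8$ that is not
flat. It is asymptotically conical and invariant under $Sp(2)Sp(1)$. Thus the
Gaussian soliton is not characterized by its topology, even among solitons of
cohomogeneity one. For this amount of symmetry the dimension is optimal:
$\R^n$ carries a non-flat shrinking soliton of cohomogeneity one if and only
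if $n\geq 8$.
\end{abstract}

\maketitle

\section{Introduction}

This paper answers the question of whether the Gaussian is the only shrinking
Ricci soliton on Euclidean space. By a shrinking soliton we mean a complete
Riemannian manifold together with a function $f$ such that
\begin{equation*}
\Ric+\Hess f=\lambda g,\qquad \lambda>0.
\end{equation*}
No curvature bound is assumed. The Gaussian soliton is the flat metric on
$\R^n$ with $f=\frac{\lambda}{2}|x|^2$.

Many results point toward uniqueness. A shrinking soliton diffeomorphic to
$\R^n$ is flat if $n\leq 3$ (see \cite{BM,CCZ}), or if it has nonnegative
sectional curvature \cite{MW}. Petersen and Wylie \cite{PW} showed that
homogeneous gradient solitons are rigid, that is, locally products of an
Einstein manifold and a Gaussian. They reached the same conclusion for
noncompact shrinking solitons of cohomogeneity one with nonnegative Ricci and
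radial curvatures. On Euclidean space, no sign of the curvature is needed for
the two largest symmetry groups. Kotschwar \cite{Kotschwar} proved that a
rotationally symmetric shrinking soliton on $\R^n$ is flat, and Feldman,
Ilmanen, and Knopf \cite{FIK} proved this for $U(n)$ invariant K\"ahler
solitons on $\mathbb{C}^n$. Conlon, Deruelle, and Sun \cite{CDS} later replaced
the symmetry in the K\"ahler case by a bound on the Ricci curvature. For mean
curvature flow in $\R^3$, the plane is the only properly embedded
self-shrinker homeomorphic to $\R^2$ \cite{Brendle}.

We show that uniqueness is false.

\begin{theorem}
\label{main} There is a non-flat shrinking soliton on $\R^8$ that is invariant
under $Sp(2)Sp(1)$. It is asymptotically conical with quadratic curvature
decay, and its holonomy group is $SO(8)$.
\end{theorem}

As far as we know, this is the first non-flat shrinking soliton on a
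contractible manifold. The K\"ahler examples in \cite{DW,FIK} and the
non-K\"ahler examples of Angenent and Knopf \cite{AK} retract onto closed
manifolds of positive dimension, and the recent example of Buttsworth and Wood
\cite{BW} is compact. Stolarski \cite{Stolarski} has shown that every
asymptotically conical shrinking soliton models a finite time singularity of a
Ricci flow on a closed manifold. So the self-similarly shrinking model of such
a singularity can be topologically trivial.

Products with Gaussians give examples in all higher dimensions. In lower
dimensions there are none with this much symmetry.

\begin{theorem}
\label{sharp} There is a non-flat shrinking soliton of cohomogeneity one on
$\R^n$ if and only if $n\geq 8$.
\end{theorem}

The proof of Theorem \ref{main} is a shooting argument in two parameters, based
on the retraction principle of Wa\.zewski \cite{Wazewski}, and it uses no
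numerical computation. One parameter is the size of the Weyl tensor at the
origin. When it is small the solution is nearly rotationally symmetric. When it
is large the solution follows a Ricci flat metric out to the cone over Jensen's
squashed Einstein metric on $S^7$ \cite{Jensen}, which it approaches at the
rate $r^{-8/3}$. Because $8/3$ lies between $2$ and $4$, the soliton equation
makes the solution cross this cone twice. The two regimes then break down in
opposite directions, and a complete solution has to lie between them.

Counting crossings of a singular cone is the method of B\"ohm \cite{Bohm} for
Einstein metrics and of Angenent and Knopf \cite{AK} for solitons. In those
papers the linear solutions on the cone oscillate infinitely often. Here they
do not, and the situation is closer to Lepin's self-similar solutions of the
semilinear heat equation \cite{Lepin}. Metrics of the form we use were studied
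by Chi \cite{Chi} in the Einstein case, and by Wink \cite{Wink} for steady and
expanding solitons. For the squashed Einstein metrics on higher dimensional
spheres the exponent $8/3$ is replaced by a number less than $2$, and our
argument gives nothing. We also do not decide whether $\R^n$, $4\leq n\leq 7$,
carries a non-flat shrinking soliton with less symmetry.

\section{Invariant Solitons on $\R^8$}

In this section we write down the equations and solve them near the origin. For
the moment we allow any $\lambda\in\R$.

Identify $\R^8$ with $\mathbb{H}^2$, and split the metric of the unit sphere as
$g_H+g_V$ along the horizontal and vertical spaces of the Hopf fibration
$S^7\to S^4$. We consider $Sp(2)Sp(1)$ invariant data
\begin{equation*}
g=dr^2+a(r)^2g_H+b(r)^2g_V,\qquad f=f(r),\qquad f(0)=0.
\end{equation*}
The orbits have Ricci eigenvalues
\begin{equation*}
\rho_a=\frac{12}{a^2}-\frac{6b^2}{a^4},\qquad
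\rho_b=\frac{2}{b^2}+\frac{4b^2}{a^4},
\end{equation*}
with multiplicities $4$ and $3$ (see \cite[Chapter 9]{Besse}). Put
\begin{equation*}
L_a=\frac{a'}{a},\qquad L_b=\frac{b'}{b},\qquad H=4L_a+3L_b,\qquad \xi=H-f'.
\end{equation*}
Then the soliton equation becomes (see \cite{DW})
\begin{equation}
\label{ode}
\begin{split}
L_a'+\xi L_a&=\rho_a-\lambda,\\
L_b'+\xi L_b&=\rho_b-\lambda,\\
\xi'&=-\lambda-4L_a^2-3L_b^2.
\end{split}
\end{equation}
We regard this as a first order system for $(a,b,L_a,L_b,\xi)$. The weighted
volume $V=a^4b^3e^{-f}$ satisfies $V'=\xi V$. Recall that a gradient soliton has
$\scal+\Delta f=n\lambda$, and that $\scal+|\nabla f|^2-2\lambda f$ is constant.
For a solution that is smooth at the origin this gives
\begin{equation}
\label{feq}
f''+\xi f'=8f''(0)-2\lambda f.
\end{equation}

The shape of the orbits is measured by $u=\log(b/a)$, which solves
\begin{equation}
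\label{ueq}
u''+\xi u'=\frac{F(u)}{a^2},\qquad F(u)=2e^{-2u}+10e^{2u}-12.
\end{equation}
The function $F$ is convex. Its zeros are $0$ and $u_*=-\frac12\log5$, which
correspond to the round and the squashed Einstein metrics, and
\begin{equation*}
F'(0)=16,\qquad F'(u_*)=-16.
\end{equation*}
The scalar curvature of the orbits is $4\rho_a+3\rho_b=7P(u)/a^2$, where
\begin{equation*}
P(u)=\tfrac67\left(e^{-2u}+8-2e^{2u}\right),\qquad P(0)=6,\qquad
P(u_*)=\tfrac{54}{5}.
\end{equation*}

Where $k=H/7$ is positive we also use the scale invariant variables
\begin{equation*}
z=\frac{L_b-L_a}{k},\qquad \sigma=\frac{1}{a^2k^2},\qquad q=\frac{f'}{k},
\qquad \ell=\frac{\lambda}{k^2},
\end{equation*}
so that
\begin{equation}
\label{Lz}
L_a=k\left(1-\tfrac37z\right),\qquad L_b=k\left(1+\tfrac47z\right),\qquad
\xi=k(7-q).
\end{equation}
A dot denotes the derivative with respect to $\tau$, where $d\tau=k\,dr$. With
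\begin{equation*}
h=-\frac{k'}{k^2}=7-q+\ell-\sigma P(u),
\end{equation*}
the system (\ref{ode}) is equivalent to
\begin{equation}
\label{auto}
\begin{split}
\dot u&=z,\\
\dot z&=\sigma F(u)-(\sigma P(u)-\ell)z,\\
\dot\sigma&=2\sigma\left(h-1+\tfrac37z\right),\\
\dot q&=7-7h+hq+\ell+\tfrac{12}{7}z^2,\\
\dot\ell&=2h\ell.
\end{split}
\end{equation}

Local existence is a special case of \cite{Buzano}. We include a proof as we
need the dependence on parameters.

\begin{proposition}
\label{local} For each $c=(\mu,\nu,\lambda)\in\R^3$ there is a solution of
(\ref{ode}) that defines a smooth soliton near the origin of $\R^8$ and has
\begin{equation*}
u=-\mu r^2+O(r^4),\qquad f=\tfrac12\nu r^2+O(r^4).
\end{equation*}
Near $r=0$ the functions $a/r$, $b/r$, and $f$ are analytic functions of
$r^2c$. If $\mu=0$ then $a=b$, and if $\nu=0$ then $f=0$.
\end{proposition}

\begin{proof}
The flat cone is the rest point $(u,z,\sigma,q,\ell)=(0,0,1,0,0)$ of
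(\ref{auto}). Write $\sigma=1+\sigma_1$. The linearization is
\begin{equation*}
\dot u=z,\quad \dot z=16u-6z,\quad \dot\sigma_1=2h_1+\tfrac67z,\quad
\dot q=-7h_1+q+\ell,\quad \dot\ell=2\ell,
\end{equation*}
where $h_1=\ell-q-6\sigma_1+\frac{36}{7}u$. Its eigenvalues are $2,2,2,-6,-8$.
The eigenspace for $2$ is three dimensional, as it consists of all vectors with
\begin{equation*}
z=2u,\qquad \sigma_1=\tfrac17(6u+\ell-q).
\end{equation*}
There are therefore no resonances on the unstable manifold, and by Poincar\'e's
theorem the flow on it is analytically linearizable. So its orbits have the
form $\tau\mapsto\Pi(e^{2\tau}c)$, where $\Pi$ is analytic near $0$ and the
$(u,q,\ell)$ components of $\Pi(c)$ are $(-\mu,\nu,\lambda)+O(|c|^2)$.

Given such an orbit, set
\begin{equation*}
k=\exp\Big(-\tau-\int_{-\infty}^{\tau}(h-1)\Big),\qquad
r=\int_{-\infty}^{\tau}\frac1k,\qquad f=\int_{-\infty}^{\tau}q,
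\end{equation*}
and $a=1/(k\sqrt\sigma)$, $b=ae^u$. Then $\ell k^2=\lambda$ and (\ref{ode})
holds. As $re^{-\tau}$ is an analytic function of $e^{2\tau}c$ that equals $1$
at $0$, the functions $a/r$, $b/r$, and $f$ are analytic in $r^2c$. Their values
at $0$ are $1$, $1$, and $0$. Finally,
\begin{equation*}
g=\frac{a^2}{r^2}\,g_{\R^8}+\frac{r^2-a^2}{r^4}\,(r\,dr)^2
+\frac{b^2-a^2}{r^4}\,r^4g_V .
\end{equation*}
The three coefficients are analytic in $r^2$, and $r\,dr$ and $r^4g_V$ are
polynomial tensors on $\R^8$. So $g$ is smooth.

The subspace $u=z=0$ is invariant and contains a two dimensional unstable
manifold, which must be the set $\mu=0$. If $\nu=0$, then (\ref{feq}) reads
$(Vf')'=-2\lambda Vf$, and $f=0$ by Gronwall's inequality.
\end{proof}

Multiplying $c$ by a positive number only rescales the metric. The Gaussian
soliton is the solution with $\mu=0$ and $\nu=\lambda$.

\begin{lemma}
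\label{sign} Let $\mu>0$. If $u\geq u_*$ on $(0,r]$, then $u'(r)<0$. If
$u(r_0)\geq0$ for some $r_0>0$, then $u'>0$ for all $r\geq r_0$.
\end{lemma}

\begin{proof}
By (\ref{ueq}) we have $(Vu')'=VF(u)/a^2$. For small $r$ both $u$ and $u'$ are
negative, and $F\leq0$ on $[u_*,0]$. This gives the first claim. If $u$ returns
to $0$, then $u'>0$ at the first return, since $u=u'=0$ would force $u$ to vanish
identically. From then on $F(u)\geq0$ and $u'$ stays positive.
\end{proof}

\section{Exit Points}

In this section we describe how a solution can fail to be complete. Unless
stated otherwise we now take
\begin{equation*}
\lambda=1,\qquad \mu\geq0,\qquad 0\leq\nu\leq1.
\end{equation*}
Let $\Omega$ be the open region where the four functions
\begin{equation}
\label{four}
L_a,\qquad L_b,\qquad 1+\xi L_a,\qquad 1+\xi L_b
\end{equation}
are positive. All solutions lie in $\Omega$ for small $r$, locally uniformly in
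$(\mu,\nu)$. We call a solution \emph{trapped} if it is defined and lies in
$\Omega$ for all $r>0$. A trapped solution is a complete shrinking soliton on
$\R^8$. The Gaussian is trapped, as it has $L_a=L_b=1/r$ and $\xi=7/r-r$.

\begin{proposition}
\label{exit} A solution that is not trapped reaches $\partial\Omega$ at a first
time $r_e$. At $r_e$ one of the functions in (\ref{four}) vanishes and has
negative derivative.
\end{proposition}

\begin{proof}
Suppose first that the solution lies in $\Omega$ on a bounded interval
$[r_0,r_1)$. There $a$ and $b$ are increasing and $\xi$ is decreasing. If $\xi$
becomes negative, then $0<L_a,L_b<1/|\xi|$ from then on, and all the variables
are bounded. If $\xi$ stays nonnegative, then $4L_a^2+3L_b^2$ is integrable by
(\ref{ode}). So $a$ and $b$ are bounded, and hence so are $L_a$ and $L_b$. In
both cases the solution extends to $r_1$. This proves the first claim.

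If $1+\xi L_b=0$ at $r_e$, then $\xi<0<L_b$ and $L_b'=\rho_b>0$. Thus
\begin{equation*}
(\xi L_b)'=\xi'L_b+\xi\rho_b<0.
\end{equation*}
If $1+\xi L_a=0$, then $L_b\leq L_a$, that is, $u'\leq0$. By Lemma \ref{sign}
we have $u\leq0$. So $\rho_a>0$ and the same computation applies.

Next suppose $L_b=0<L_a$. Then $L_b'\leq0$. If $L_b'=0$, we get
\begin{equation*}
L_b''=\rho_b'=-16\frac{b^2}{a^4}L_a<0,
\end{equation*}
which makes $L_b$ negative just before $r_e$. So $L_b'<0$. The case $L_a=0<L_b$
is the same, with $\rho_a'=-12b^2L_b/a^4$.

Finally suppose $L_a=L_b=0$. Both derivatives are nonpositive. They cannot both
vanish, as uniqueness for (\ref{ode}) would then make $a$ and $b$ constant.
\end{proof}

On the closure of $\Omega$ define
\begin{equation*}
w_i=\frac{L_i}{L_i+(1+\xi L_i)}\in[0,1],\qquad i=a,b.
\end{equation*}
We have $w_i=0$ exactly when $L_i=0$, and $w_i=1$ exactly when $1+\xi L_i=0$.
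Also $w_b-w_a$ has the same sign as $L_b-L_a=u'$. The \emph{exit point} of a
solution that is not trapped is
\begin{equation*}
E(\mu,\nu)=(w_a,w_b)(r_e)\in\partial[0,1]^2 .
\end{equation*}
By Proposition \ref{exit} such a solution leaves the closure of $\Omega$
immediately after $r_e$. So nearby solutions also exit, and $r_e$ and $E$ depend
continuously on the solution.

We can locate the exit points along three sides of the parameter domain.

\begin{lemma}
\label{edges} Whenever they are defined, $E(\mu,0)\neq(1,1)$ and
$E(\mu,1)\neq(0,0)$. If $\nu<1$, then $E(0,\nu)$ is defined and equals $(0,0)$.
\end{lemma}

\begin{proof}
If $\nu=0$, then $f=0$. So $\xi=H\geq0$ up to $r_e$, and $w_i=1$ is impossible.

If $\nu=1$, then $\scal=8-\Delta f$ vanishes at the origin. The soliton identity
$\Delta\scal-\langle\nabla f,\nabla\scal\rangle=2\,\scal-2|\Ric|^2$ gives
\begin{equation*}
(V\scal')'\leq2V\scal .
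\end{equation*}
By Gronwall's inequality $\scal\leq0$, and so $\scal'\leq0$. On the other hand
\begin{equation*}
\scal'=2\Ric(\partial_r,\partial_r)f'=2(1-f'')f'.
\end{equation*}
As $f'>0$ for small $r$, it follows that $f''\geq1$ throughout. At a point where
$L_a=L_b=0$ we then have $H'=\xi'+f''\geq0$. But the proof of Proposition
\ref{exit} shows that $H'<0$ if the solution exits at such a point.

If $\mu=0$ and $\nu<1$, the solution is rotationally symmetric and has positive
scalar curvature at the origin. By Kotschwar's theorem \cite{Kotschwar} it is not
complete, so it exits. Since $a=b$, the exit point is $(0,0)$ or $(1,1)$. It is
$(0,0)$ when $\nu=0$, and hence for all $\nu<1$ by continuity.
\end{proof}

\begin{lemma}
\label{small} There is $\mu_0>0$ such that $w_b<w_a$ at the exit point of every
solution with $0<\mu\leq\mu_0$ that is not trapped.
\end{lemma}

\begin{proof}
By Lemma \ref{sign} it is enough to show that $u>u_*$ on $(0,r_e]$. Consider a
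sequence of such solutions with $\mu_j\to0$ and $\nu_j\to\nu$. If $\nu<1$, the
limit solution exits by Lemma \ref{edges}. The exit times then converge, and
$u_j\to0$ uniformly up to exit.

If $\nu=1$, the limit is the Gaussian. For large $j$ the solution lies in
$\Omega$ and has $u>-1/4$ on $(0,4]$, and $\xi(4)<-2$. Let $v=-u'$. For
$4\leq r\leq r_e$, as long as $u\geq u_*$, we have
\begin{equation*}
v'\geq2v>0,\qquad v\leq L_a\leq\tfrac12 .
\end{equation*}
Hence $u(4)-u(r)\leq v(r)/2\leq1/4$. So $u$ stays above $-1/2>u_*$.
\end{proof}

\section{The Squashed Cone}

In this section we study the solutions with $\mu$ large. After rescaling they
converge to the Ricci flat solution with $(\mu,\nu,\lambda)=(1,0,0)$. This metric
belongs to the families studied in \cite{Chi}, but we need an estimate for its
rate of convergence.

\begin{proposition}
\label{flat} The Ricci flat solution is defined for all $\tau$ and satisfies
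$u>u_*$ and $-\frac{40}{27}<z<0$. As $\tau\to\infty$ we have
$(u,z,\sigma)\to(u_*,0,\frac59)$ and
\begin{equation*}
\liminf\frac{z}{u-u_*}>-3.
\end{equation*}
\end{proposition}

\begin{proof}
Here $q=\ell=0$, so the fourth equation in (\ref{auto}) gives
$\sigma P=6(1-\frac{2}{49}z^2)$. The system reduces to
\begin{equation*}
\dot u=z,\qquad \dot z=-6\left(1-\tfrac{2}{49}z^2\right)(z+\gamma(u)),\qquad
\gamma=-F/P.
\end{equation*}
In terms of $x=5e^{2u}-1$, which runs over $[0,4]$ for $u\in[u_*,0]$, we have
\begin{equation*}
\gamma=\frac{35}{3}\,\frac{x(4-x)}{D},\qquad
\frac{d\gamma}{du}=\frac{70}{3}\,\frac{252+126x-154x^2-28x^3}{D^2},
\end{equation*}
where $D=63+36x-2x^2$. In particular $0\leq\gamma\leq\frac{20}{27}$ on this
interval, and $d\gamma/du$ equals $\frac{40}{27}$ at $u_*$ and $-\frac83$ at $0$.

We claim that the orbit stays in the region
\begin{equation*}
u_*<u<0,\qquad -2\gamma(u)<z<0.
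\end{equation*}
It starts there, since $u<0$, $z\sim2u$, and $2\gamma\sim-\frac{16}{3}u$ as
$\tau\to-\infty$. The two corners of the region are rest points. On the side
$z=0$ we have $\dot z=-6\gamma<0$. On the side $z=-2\gamma$ we have
\begin{equation*}
\frac{d}{d\tau}(z+2\gamma)
=\gamma\Big(6-\frac{48}{49}\gamma^2-4\frac{d\gamma}{du}\Big),
\end{equation*}
and this is positive provided
\begin{equation*}
140\,(252+126x-154x^2-28x^3)+200\,x^2(4-x)^2<9D^2.
\end{equation*}
For $0\leq x\leq4$ the left side is at most $35280+17640x$. Since
$D\geq63+28x$, the right side is at least $35721+31752x$. This proves the claim.

As $u$ is decreasing, the orbit converges to the rest point $(u_*,0)$, and
$\sigma\to6/P(u_*)=\frac59$. Finally $z>-2\gamma$, and
$2\gamma/(u-u_*)\to\frac{80}{27}<3$.
\end{proof}

Let $a=b=\varphi$ be the rotationally symmetric solution with parameter $\nu$.
Since the squashed metric is Einstein,
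\begin{equation*}
a=\frac{3}{\sqrt5}\,\varphi,\qquad b=\frac35\,\varphi
\end{equation*}
is another solution of (\ref{ode}), with the same $f$, $L_a$, $L_b$, and $\xi$.
We call it the \emph{squashed solution} with parameter $\nu$. It has $u=u_*$ and
a conical singularity at $r=0$. For any solution we write $y=u-u_*$.

\begin{proposition}
\label{match} Let $\mu_j\to\infty$ and $\nu_j\to\nu$. After passing to a
subsequence there are $r_0>0$ and $r_j>0$ with the following properties.
\begin{enumerate}
\item The $j$th solution lies in $\Omega$ on $(0,r_j]$, and the squashed
solution with parameter $\nu$ lies in $\Omega$ on $(0,r_0]$.
\item After translating $r_j$ to $r_0$, the solutions converge to this squashed
solution, smoothly on compact subsets of its domain.
\item We have $y_j(r_j)>0$, and the translates of $y_j/y_j(r_j)$ converge to a
solution of
\begin{equation}
\label{lin}
\hat y''+\xi\hat y'+\frac{16}{a^2}\,\hat y=0
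\end{equation}
on the squashed solution. On $(0,r_0]$ it satisfies $\hat y>0$ and
$\hat y'\geq-3k\hat y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Rescale the $j$th solution so that its parameters are
$(1,\lambda_j\nu_j,\lambda_j)$, where $\lambda_j=1/\mu_j$. This changes the orbit
of (\ref{auto}) only by a shift of $\tau$. Introduce $q_1=q/\ell$ and
$f_1=f/\ell$. By (\ref{feq}),
\begin{equation}
\label{extra}
\dot q_1=8\nu_j-2f_1\ell-(7-q_1\ell+h)q_1,\qquad \dot f_1=q_1-2hf_1.
\end{equation}
Substitute $q=q_1\ell$ in (\ref{auto}), and replace the equation for $q$ by
(\ref{extra}). The result is a smooth system for $(u,z,\sigma,q_1,f_1,\ell)$ that
depends on the parameter $\nu_j$. With parameter $\nu$ it has the rest point
\begin{equation*}
X=\left(u_*,\,0,\,\tfrac59,\,\nu,\,\tfrac{\nu}{2},\,0\right),
\end{equation*}
at which $h=1$. The linearization at $X$ is block triangular. The variable $\ell$
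has eigenvalue $2$. The block $\dot y=z$, $\dot z=-\frac{80}{9}y-6z$ has
eigenvalues $-\frac83$ and $-\frac{10}{3}$. The variables $\sigma,q_1,f_1$ have
eigenvalues $-12,-8,-2$. So, up to a shift of $\tau$, only one orbit with
$\ell>0$ emanates from $X$. The squashed solution is such an orbit.

At a fixed $\tau$ the functions $q$ and $f$ are analytic in $(\lambda_j,\nu_j)$
and vanish when $\lambda_j=0$, while $\ell=\lambda_j/k^2$. So the $j$th orbit
converges to an orbit in $\{\ell=0\}$ whose first three components are those of
the Ricci flat solution. By Proposition \ref{flat} and (\ref{extra}), this limit
orbit tends to $X$.

Let $\zeta$ denote the first five coordinates minus their values at $X$. Then
\begin{equation*}
\dot\zeta=A\zeta+O(|\zeta|^2+\ell+|\nu_j-\nu|),
\end{equation*}
and we can choose an inner product with
$\langle A\zeta,\zeta\rangle\leq-|\zeta|^2$. Fix a small $\varepsilon$ and a much
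smaller $\ell_0$, and let
\begin{equation*}
U=\{|\zeta|\leq\varepsilon,\ 0\leq\ell\leq\ell_0\}.
\end{equation*}
For large $j$ the vector field points into $U$ along $|\zeta|=\varepsilon$, and
$\ell\leq\dot\ell\leq3\ell$ in $U$. Choose $\tau_0$ at which the limit orbit has
$|\zeta|<\varepsilon$, $y>0$, and $-3<z/y<0$. For large $j$ the $j$th orbit has
these properties as well. It then stays in $U$ from $\tau_0$ until the time
$\tau_j$ at which $\ell=\ell_0$, and $\tau_j\to\infty$.

Shift $\tau_j$ to $0$. Any limit of the shifted orbits lies in $U$ for all
negative times. So it emanates from $X$ and is the squashed solution. Return to
the scale $\lambda=1$, in which $k=\ell^{-1/2}$, and let $r_j$ and $r_0$ be the
points corresponding to $\tau=0$. Then (2) follows from continuous dependence for
(\ref{ode}). Up to $\tau_j$ we have $|z|<\frac74$ and $q<7$, by Proposition
\ref{flat} before $\tau_0$ and by the smallness of $U$ afterwards. The same
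holds for the limit. So (1) follows from (\ref{Lz}).

For (3), note that $p=z/y$ satisfies
\begin{equation*}
\dot p=\frac{\sigma F(u)}{y}-(\sigma P-\ell)p-p^2
=-\left(p+\tfrac83\right)\left(p+\tfrac{10}{3}\right)+O(\varepsilon)
\end{equation*}
in $U$ when $-3\leq p\leq0$. This is positive at $p=-3$ and negative at $p=0$.
So $y_j>0$ and $-3<p<0$ on $[\tau_0,\tau_j]$. By (\ref{ueq}), the function
$y_j/y_j(r_j)$ solves a linear equation whose coefficients converge to those of
(\ref{lin}). Its initial data at $r_j$ are bounded, so a subsequence converges.
The bounds on $p$ pass to the limit.
\end{proof}

We can now see that large values of $\mu$ behave in the opposite way to those in
Lemma \ref{small}.

\begin{lemma}
\label{large} There are $\delta\in(0,1)$ and $\mu_1>\mu_0$ such that the
following holds for every solution with $\mu\geq\mu_1$ that is not trapped. If
$\nu\geq1-\delta$, then $w_b>w_a$ at the exit point. If $\nu\leq1-\delta$, then
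the exit point is not $(1,1)$.
\end{lemma}

\begin{proof}
For the first claim it suffices to consider a sequence with $\mu_j\to\infty$ and
$\nu_j\to1$. The squashed solution with parameter $1$ is the cone with
$a^2=\frac95r^2$, $k=1/r$, and $\xi=7/r-r$. It lies in $\Omega$ for all $r$, and
(\ref{lin}) becomes
\begin{equation*}
\hat y''+\Big(\frac7r-r\Big)\hat y'+\frac{80}{9r^2}\,\hat y=0.
\end{equation*}
This has a basis of solutions $r^{-8/3}(1+O(r^2))$ and $r^{-10/3}(1+O(r^2))$.
Since $\hat y>0$ and $r\hat y'\geq-3\hat y$ near $0$, the function $\hat y$ is a
positive multiple of the first one, which is
\begin{equation*}
r^{-8/3}\sum_{i\geq0}c_ir^{2i},\qquad c_0=1,\qquad
c_i=\frac{3i-7}{2i(3i+1)}\,c_{i-1}.
\end{equation*}
Exactly two of the factors $3i-7$ are negative. So $c_i>0$ for all $i\geq2$, and
$c_i\geq c_{i-1}/(4i)$ for $i\geq5$. It follows that $\hat y$ is eventually
positive and grows faster than any exponential. We can therefore find
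$r_1\geq\max\{4,r_0\}$ with $\hat y'(r_1)>\hat y(r_1)>0$.

By Proposition \ref{match}, for large $j$ the $j$th solution reaches a point
before $r_e$ at which
\begin{equation*}
y'>y>0,\qquad \xi<-2,\qquad a^2>16.
\end{equation*}
The last two inequalities persist up to $r_e$. Convexity gives $F(u)\geq-16y$. So
at a later point with $y'=y>0$ we would have
\begin{equation*}
(y'-y)'=(-\xi-1)y+\frac{F(u)}{a^2}\geq y-\frac{16y}{a^2}>0.
\end{equation*}
Thus $y'>y>0$ up to $r_e$, and $w_b>w_a$ there.

Now fix $\delta$ and consider a sequence with $\mu_j\to\infty$ and
$\nu_j\to\nu\leq1-\delta$. The squashed solution has the same $L_a$, $L_b$, and
$\xi$ as the rotationally symmetric one. By Lemma \ref{edges} and Proposition
\ref{exit} it leaves $\Omega$ transversally at the exit point $(0,0)$. So
$E(\mu_j,\nu_j)\to(0,0)$ by Proposition \ref{match}. The second claim follows
after increasing $\mu_1$.
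\end{proof}

\section{Existence}

In this section we prove Theorem \ref{main}. We first find the soliton and then
determine its geometry at infinity.

\begin{proposition}
\label{exists} Some solution with $\mu_0\leq\mu\leq\mu_1$ and $0\leq\nu\leq1$ is
trapped.
\end{proposition}

\begin{proof}
If not, then $E$ is a continuous map from the rectangle
$[\mu_0,\mu_1]\times[0,1]$ to $\partial[0,1]^2$. Identify the target with
$\R/2\pi\mathbb{Z}$ in such a way that $(0,0)$ corresponds to $0$ and $(1,1)$ to
$\pi$, with the arc $w_b<w_a$ corresponding to $(0,\pi)$ and the arc $w_b>w_a$ to
$(-\pi,0)$. By Lemma \ref{edges} we can lift $E$ to a continuous real function
$\theta$ with
\begin{equation*}
-\pi<\theta(\mu,0)<\pi\qquad\text{for all }\mu.
\end{equation*}

Along the side $\mu=\mu_0$, Lemma \ref{small} shows that $\theta$ stays in
$(0,\pi)$. Along the side $\mu=\mu_1$, Lemma \ref{large} shows that $\theta$
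stays in $(-\pi,\pi)$ for $\nu\leq1-\delta$, and then in $(-\pi,0)$ for
$\nu\geq1-\delta$. Thus
\begin{equation*}
\theta(\mu_1,1)<0<\theta(\mu_0,1).
\end{equation*}
So $E(\mu,1)=(0,0)$ for some $\mu$, which contradicts Lemma \ref{edges}.
\end{proof}

\begin{proposition}
\label{conical} For a trapped solution with $\mu>0$, the ratios $a/r$ and $b/r$
have positive finite limits as $r\to\infty$, and the curvature is $O(r^{-2})$.
\end{proposition}

\begin{proof}
Since $\xi'\leq-1$ and $0<L_i<1/|\xi|$ for large $r$, we have $L_i=O(1/r)$ and
$\xi'=-1+O(r^{-2})$. After adding a constant to $r$ we may assume that
$\xi=-r+O(1/r)$.

If $u$ were ever nonnegative, Lemma \ref{sign} and (\ref{ueq}) would give
$u'>0$ and $u''\geq-\xi u'$ from then on. This is impossible, as $u'<L_b\to0$.
So $b<a$. In particular $\rho_a$ and $\rho_b$ are positive and $O(b^{-2})$.
Integrating (\ref{ode}) from infinity gives
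\begin{equation}
\label{integral}
L_i(r)=\int_r^\infty\frac{V(s)}{V(r)}\,(1-\rho_i(s))\,ds,\qquad
\int_r^\infty\frac{V(s)}{V(r)}\,ds=\frac1r+O(r^{-3}).
\end{equation}

Suppose that $b$ is bounded. As $a$ and $b$ are increasing, $\rho_a$ and $\rho_b$
have limits, and $rL_i\to1-\lim\rho_i$. Since $L_b$ is integrable, $\rho_b\to1$.
If $a\to\infty$, then $b^2$ increases to $2$. So $\rho_b>1$, and
(\ref{integral}) makes $L_b$ negative. If $a$ is bounded, then also
$\rho_a\to1$. The function $S=4\rho_a+3\rho_b$ satisfies
\begin{equation*}
S'=-8\rho_aL_a-6\rho_bL_b<0.
\end{equation*}
So $S>7$, and (\ref{integral}) makes $H$ negative. Both conclusions are false in
$\Omega$.

Thus $a,b\to\infty$, so $\rho_i\to0$ and $rL_i\to1$. Then $a,b\geq r^{1/2}$ for
large $r$, so $\rho_i=O(1/r)$ and $L_i=1/r+O(r^{-2})$. This shows that $a/r$ and
$b/r$ have positive finite limits. Now $\rho_i=O(r^{-2})$, so
$L_i=1/r+O(r^{-3})$ and, by (\ref{ode}), $L_i'=O(r^{-2})$. The curvature bound
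follows from the Gauss, Codazzi, and radial curvature equations.
\end{proof}

We can now finish the proof of Theorem \ref{main}.

\begin{theorem}
There is a non-flat, asymptotically conical, $Sp(2)Sp(1)$ invariant shrinking
soliton on $\R^8$ with quadratic curvature decay and holonomy $SO(8)$.
\end{theorem}

\begin{proof}
Take the trapped solution from Proposition \ref{exists}. It is not flat, since
$\mu>0$ and so the small distance spheres around the origin are not round. By
Proposition \ref{conical} it has quadratic curvature decay and is asymptotic to a
cone $dr^2+r^2(\alpha^2g_H+\beta^2g_V)$ with $\alpha,\beta>0$.

A connected group of isometries that fixes a point preserves the de Rham
decomposition of the tangent space there. As $Sp(2)Sp(1)$ acts irreducibly on
$\R^8$, the metric is irreducible. It is not Einstein: tracing the equation for
an Einstein soliton shows that $\Hess f$ is a multiple of $g$, and curvature
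decay would force the metric to be Ricci flat, so that $\Hess f=g$ and the metric
is flat. By Berger's classification the holonomy is therefore $SO(8)$ or $U(4)$.
In the second case the parallel complex structure is unique up to sign, and
hence invariant. But $Sp(2)Sp(1)$ preserves no complex structure on $\R^8$.
\end{proof}

\section{Lower Dimensions}

In this section we prove Theorem \ref{sharp}. For $n\geq8$ the product of our
soliton with the Gaussian on $\R^{n-8}$ has cohomogeneity one. For $n\leq7$ the
point is that on the spheres which can occur, longer directions have larger Ricci
curvature. This is what fails on $S^7$ when $u_*<u<0$.

\begin{lemma}
\label{order} Let $2\leq d\leq7$, and let $g$ be a metric on $S^{d-1}$ that is
invariant under a transitive closed subgroup of $SO(d)$. Let $X$ and $Y$ be
$g$-unit eigenvectors for the largest and smallest eigenvalues of $g$ with
respect to the round metric. Then $\Ric(X,X)\geq\Ric(Y,Y)$.
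\end{lemma}

\begin{proof}
By the classification of transitive actions on spheres (see \cite{Ziller}), $g$
is round, a Berger metric on $S^5$, or a left invariant metric on $S^3$. If a
Berger metric on $S^5$ has vertical and horizontal eigenvalues $b^2$ and $a^2$,
then its vertical and horizontal Ricci curvatures differ by $6(b^2-a^2)/a^4$. On
$S^3$, with eigenvalues $x_1\geq x_2\geq x_3$, Milnor's formulas \cite{Milnor}
give
\begin{equation*}
\Ric(X,X)-\Ric(Y,Y)=\frac{4(x_1-x_3)(x_1+x_3-x_2)}{x_1x_2x_3}\geq0.\qedhere
\end{equation*}
\end{proof}

\begin{theorem}
If $n\leq7$, then every shrinking soliton of cohomogeneity one on $\R^n$ is flat.
\end{theorem}

\begin{proof}
Split the soliton as $N\times\R^{n-d}$, where $N$ has no Euclidean factor, and
suppose that $d=\dim N>0$. Then $d\geq2$, and $N$ is contractible and so
noncompact. By \cite[Lemma 2.1]{PW} it is a shrinking soliton, and by \cite{CZ}
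its potential $f$ is proper and bounded below. If $\psi$ is an isometry of $N$,
then $f\circ\psi-f$ has parallel gradient and is therefore constant. Comparing
minima shows that $f\circ\psi=f$. So the identity component $G$ of the isometry
group of $N$ is compact.

Isometries preserve the splitting, so $G$ acts with cohomogeneity one. Thus $N$
is a vector bundle over an orbit. This orbit is a closed contractible manifold,
that is, a point. Hence
\begin{equation*}
N=\R^d,\qquad g=dr^2+g_r,\qquad f=f(r),
\end{equation*}
where $g_r$ is a family of $G$ invariant metrics on $S^{d-1}$. With
$L=\frac12g_r^{-1}g_r'$ and $\xi=\mathrm{tr}\,L-f'$, the soliton equation gives
\begin{equation*}
L'+\xi L=\Ric_{g_r}-\lambda I,\qquad \xi'=-\lambda-|L|^2.
\end{equation*}

For a fixed vector $Z$ and covector $\omega$ on $S^{d-1}$, each of length one in
the round metric, put $\phi(r)=\log|Z|_{g_r}+\log|\omega|_{g_r}$. Let
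$\Lambda(r)$ be the maximum of $\phi(r)$ over all such pairs. It is half the
logarithm of the ratio of the extreme eigenvalues of $g_r$. If $X$ and $Y$ are
the $g_r$-unit vectors in the directions of $Z$ and $\omega^\sharp$, then
differentiation and the Cauchy--Schwarz inequality give
\begin{equation*}
\phi'=\langle LX,X\rangle-\langle LY,Y\rangle,\qquad
\phi''\geq\langle L'X,X\rangle-\langle L'Y,Y\rangle.
\end{equation*}
By Lemma \ref{order}, $\phi''+\xi\phi'\geq0$ at any point where $\phi=\Lambda$.
Choose $v$ with $v'=-\xi$. We have shown that $\Lambda$ is a convex function of
$s=\int e^{v}dr$.

Now $\Lambda\geq0$, and $\Lambda\to0$ as $r\to0$. If $\Lambda$ does not vanish
identically, convexity gives $\Lambda'\geq ce^{v}$ for some $c>0$ and almost all
large $r$. Since $|\Lambda'|\leq2|L|$, we get
\begin{equation*}
v''\geq\lambda+\tfrac14c^2e^{2v}.
\end{equation*}
This forces $v$ to blow up at a finite $r$, contrary to completeness. So
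$\Lambda=0$ and $N$ is rotationally symmetric. Then $N$ is flat by
\cite{Kotschwar}, or by \cite{BM} if $d=2$, which contradicts the choice of $N$.
\end{proof}

\end{document}
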